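\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathcal P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Localization for non-self-adjoint quasi-periodic operators]{Localization, completeness and area of the spectrum for non-self-adjoint quasi-periodic operators}
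\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Anderson localization for quasi-periodic Schr\"odinger operators with complex analytic potential and positive Lyapunov exponent, for almost every frequency and phase. If the exponent is positive on the whole spectrum, the exponentially decaying root vectors are complete. With one frequency, localization holds at every Diophantine frequency for real trigonometric polynomials with complex phase, for large potentials, and wherever the winding number jumps by one. We also prove, for every irrational frequency, that in the region of positive exponent the spectrum has zero area and equals the support of the density of states.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the operators
\begin{equation}\label{op}
(H(x)\psi)_n=\psi_{n+1}+\psi_{n-1}+v(x+n\alpha)\psi_n
\end{equation}
on $\ell^2(\Z)$. Here $x\in\T^d=\R^d/\Z^d$, the vector $(1,\alpha)$ is rationally independent, and $v$ is \emph{complex-valued} and holomorphic for $|\im z|<h$. Let $\Sigma_y$ be the spectrum of $H(x+\ii y)$, which does not depend on $x$, and let $L(E,y)$ be its Lyapunov exponent. We put
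\[
\Sigma=\Sigma_0,\qquad L(E)=L(E,0),\qquad \PP=\{E\in\CC:L(E)>0\}.
\]
A complex phase is covered by taking $v(\cdot+\ii y)$ as the potential.

For $d=1$, Avila's accelerations $\omega^\pm=\frac1{2\pi}\partial_y^\pm L$ are integers \cite{Av}. We write $[\omega]=\omega^+-\omega^-$. Wang--Wang--You--Zhou \cite{WWYZ} identified $\omega^\pm$ with the winding numbers of non-Hermitian physics when $L>0$, so $[\omega]$ is the jump of the winding number. They also showed that $\mathcal N=\frac1{2\pi}\Delta L$ is the density of states, provided $\{L=0\}$ has zero area.

Both results describe large finite truncations. Two questions about the operator itself remain. Does $L>0$ mean that it is localized? Can its spectrum be two-dimensional where $L>0$? We address both.

\subsection{Anderson localization}
In the physics of non-Hermitian quasi-crystals, the topological transition is identified with a localization transition \cite{Lo,LZC}, and $L>0$ serves as the criterion for localization. To justify this one has to produce eigenfunctions and show that there are enough of them. For self-adjoint operators this is done by the spectral theorem and Shnol's theorem, and neither is available here.

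A \emph{root vector} with eigenvalue $E$ is a nonzero element of $\ker(H-E)^k\subset\ell^2(\Z)$ for some $k$. The root vectors are \emph{complete} if their span is dense.

\begin{definition}
$H=H(x)$ is \emph{localized} in an open set $U\subset\PP$ if the following hold.
\begin{enumerate}[label={\rm(L\arabic*)}]
\item For $E\in U$, every nonzero polynomially bounded solution of $H\psi=E\psi$ satisfies
$\lim_{|n|\to\infty}|n|^{-1}\log(|\psi_n|+|\psi_{n+1}|)=-L(E)$, and every root vector with eigenvalue $E$ decays at least at this rate.
\item The eigenvalues are dense in $\Sigma\cap U$.
\item If $\phi\in\ell^2(\Z)$ is orthogonal to all root vectors with eigenvalue in $U$, then each function $\langle(H-E)^{-1}\delta_m,\phi\rangle$ extends holomorphically from $U\setminus\Sigma$ to $U$.
\end{enumerate}
\end{definition}

For self-adjoint $H$, (L3) says that the spectrum in $U$ is pure point. For $U=\CC$ it is equivalent to completeness, by Liouville's theorem. Note that $\PP=\CC$ as soon as $L>0$ on $\Sigma$.

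\begin{theorem}\label{ae}
Let $v\in C^\omega(\T^d,\CC)$. For almost every $(\alpha,x)$ the following hold.
\begin{enumerate}[label={\rm(\arabic*)}]
\item If $d=1$, then $H(x)$ is localized in $\PP$.
\item For any $d$, {\rm(L1)} holds in $\PP$. If $L>0$ on $\Sigma$, the root vectors are complete.
\end{enumerate}
\end{theorem}

Physical models come with a prescribed frequency, usually the golden mean. We write $\alpha\in\mathrm{DC}(\kappa,\tau)$ if $\|\langle k,\alpha\rangle\|_\T\ge\kappa|k|^{-\tau}$ for all $k\ne0$, and call $\alpha$ Diophantine if this holds for some $\kappa,\tau>0$.

\begin{theorem}\label{fixed}
Let $d=1$ and let $\alpha$ be any Diophantine number. For almost every $x$, the operator $H(x)$ is localized
\begin{enumerate}[label={\rm(\arabic*)}]
\item in the open set $\{E\in\PP:[\omega](E,0)\le1\}$, for every $v\in C^\omega(\T,\CC)$;
\item in $\PP$, if $v=v_0(\cdot+\ii y)$ with $y\in\R$ and $v_0$ a nonconstant real trigonometric polynomial;
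\item in $\PP=\CC$, if $v=\lambda v_0$ with $v_0\in C^\omega(\T,\CC)$ nonconstant, $\lambda\in\CC$ and $|\lambda|>\lambda_0(v_0)$. The threshold does not depend on $\alpha$.
\end{enumerate}
\end{theorem}

In case (2), if $v_0$ has degree $p$, Herman's bound gives $L\ge\log|\hat v_0(p)|+2\pi p|y|$. The root vectors are therefore complete whenever this quantity is positive. In particular:

\begin{corollary}
Let $v(x)=2\lambda\cos2\pi(x+\ii y)$ with $|\lambda|e^{2\pi|y|}>1$. For every Diophantine $\alpha$ and almost every $x$, $H(x)$ has a complete system of exponentially decaying root vectors.
\end{corollary}

Up to the normalization of the period, this threshold is the topological transition point found in \cite[Corollary 1.1]{WWYZ}.

Let us recall earlier results. For real potentials, nonperturbative localization is due to Jitomirskaya \cite{J} for the almost Mathieu operator, and to Bourgain--Goldstein \cite{BG} for analytic potentials and almost every frequency. Theorem \ref{ae} is the non-self-adjoint counterpart of the latter. At a fixed Diophantine frequency, Eliasson \cite{El} obtained pure point spectrum at large coupling. Exponential decay was proved recently by Cao--Shi--Zhang \cite{CSZ} and Li--Wang--You--Zhou \cite{LWYZ}, with a threshold depending on $\alpha$. Acceleration one is treated in \cite{HS,GJ}.

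For complex potentials, the localization results we know of use special structure or perturbation theory. Examples are Sarnak's analysis of $v=\lambda e^{2\pi\ii x}$ \cite{Sa}, and KAM diagonalization when the values of the potential are non-resonant (see \cite{SW} and its references). The subcritical side of the transition is studied in \cite{WYZ1}.

\begin{remark}
We do not claim that the root vectors form a basis, which is a stronger property for non-normal operators \cite{Da}. We also leave open whether Theorem \ref{ae}(1) holds at every Diophantine frequency for every complex analytic $v$.
\end{remark}

\subsection{Area of the spectrum and density of states}
Two-dimensional spectra occur for random operators \cite{Da}, and for certain quasi-periodic operators that are not of the form \eqref{op} \cite{WYZ2}. For \eqref{op} with one frequency, a positive exponent rules them out, with no arithmetic condition.

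\begin{theorem}\label{area}
Let $d=1$, $\alpha\in\R\setminus\mathbb Q$ and $v\in C^\omega(\T,\CC)$. Then $\Sigma\cap\PP$ has zero area, and $\Sigma\cap\PP=\supp\mathcal N\cap\PP$.
\end{theorem}

The hypothesis in the Thouless formula of \cite{WWYZ} is thus equivalent to $\Sigma$ having zero area. For real potentials with a complex phase, $\{L=0\}\subset\R$ by \cite[Lemma 5.3]{WWYZ}, and we obtain the following.

\begin{corollary}\label{real}
If $v\in C^\omega(\T,\R)$, $\alpha$ is irrational and $|y|<h$, then $\Sigma_y$ has zero area and is the support of the density of states of $H(x+\ii y)$.
\end{corollary}

For real potentials and real phase, the analogous question is whether the supercritical spectrum contains an interval. It was settled in \cite{GJY}; see also \cite{GS11,HSY}.

\subsection{Methods of the proof}
For Theorem \ref{area} we consider the zeros, in the phase, of the trace of a transfer matrix. At spectral energies a positive proportion of them are exponentially close to the real axis. The resultant of the trace and its reflection is then abnormally small at $(E,\bar E)\in\CC^2$. If this happens on a set of positive density, plurisubharmonicity spreads the smallness to a complex neighborhood, and the spectrum contains a disc.

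For completeness, we integrate the Green's function along contours that cross the spectrum at non-resonant energies. We cut the enclosed region into smaller and smaller rectangles and keep those that resonate near the origin. In the absence of double resonances, their contributions converge to an operator annihilated by a polynomial in $H$. This replaces Shnol's theorem.

At a fixed frequency, we measure double resonances by a subharmonic function of $E$. A set of doubly resonant energies that is not extremely small must spread through the complex plane. It then reaches an energy at which all jumps of the winding number are at most one, and there it violates the zero count.

Several ingredients are borrowed. Zeros are counted by the acceleration as in \cite{HS,WWYZ}. Resultants, Cartan's estimate and almost invariance were applied to resonances by Goldstein--Schlag \cite{GS08,GS11}. The finite-volume Green's function bounds and the semi-algebraic elimination of frequencies follow \cite{BG,Bo}. Continuation through the spectrum is in the spirit of Gonchar's quasi-analytic continuation by rapid rational approximation.

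\section{Preliminary}
We write $\D(E,r)$ for an open disc. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Cocycles and global theory}
Put
\[
S(z)=\begin{pmatrix}E-v(z)&-1\\1&0\end{pmatrix},\quad M_n(z)=S(z+n\alpha)\cdots S(z+\alpha),\quad w_n(z,E)=\frac1n\log\|M_n(z)\|.
\]
Then $w_n\ge0$ is continuous and plurisubharmonic, and $L(E,y)=\lim\int w_n(x+\ii y,E)\dd x$. For a solution of $H(z)\psi=E\psi$, the vectors $\Psi_j=(\psi_{j+1},\psi_j)^T$ satisfy $\Psi_n=M_n\Psi_0$. Up to sign, the entries of $M_n$ are the determinants of $H(z)-E$ restricted to $[1,n]$, $[1,n-1]$, $[2,n]$ and $[2,n-1]$. We use the following known facts.

\begin{enumerate}[label=(G\arabic*)]
\item $E\notin\Sigma_y$ if and only if the cocycle is uniformly hyperbolic on $\im z=y$ (Ge--Jitomirskaya--You--Zhou; see \cite[Proposition 2.1]{WWYZ}). This condition is open in $(E,y)$. Where it holds, $L$ is positive and harmonic in $E$, and $w_n\to L$ locally uniformly. It fails exactly when some $H(x+\ii y)-E$ has a nonzero bounded solution \cite{SS}, and one can then arrange $|\Psi_j|\le|\Psi_0|$ for all $j$.
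\item $L$ is continuous \cite{BJ,Bo05,Av}, subharmonic in $E$ and convex in $y$. By unique ergodicity, $w_n\le L+o(1)$ uniformly on compact sets \cite{Fu}.
\item Let $d=1$. Then $\omega^\pm\in\Z$, and if $L(E,y)>0$, then $E\in\Sigma_y$ if and only if $[\omega](E,y)>0$ \cite{Av}. By (G2), $[\omega]$ is upper semicontinuous, and $\omega^\pm$ are locally constant near points where $[\omega]=0$.
\end{enumerate}

\begin{definition}
A phase $z$ is an \emph{$s$-center} for $E$ if $H(z)\psi=E\psi$ has a solution with $|\Psi_0|=1$ and $|\Psi_j|\le2+1/s$ for $|j|\le s$.
\end{definition}

The term $1/s$ gives \emph{stability}: if $s'>s$, an $s'$-center remains an $s$-center when the numbers $E-v(z+j\alpha)$, $|j|\le s$, are changed by at most $e^{-Cs}$. By (G1), a compact set of uniformly hyperbolic $(E,y)$ carries no $s$-centers for large $s$.

\begin{lemma}\label{small}
If $z$ is an $s$-center and $0\le k,l\le s$, then
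\[
\|M_{k+l}(z-k\alpha)\|\le3\|M_k(z-k\alpha)\|+3\|M_l(z)\|.
\]
\end{lemma}
\begin{proof}
Let $P=M_l(z)$, $Q=M_k(z-k\alpha)$ and $|\xi|=1$. Write $Q\xi=a\Psi_0+b\Psi_0^\perp$. Then $|a|\le\|Q\|$ and $|b|=|\det(Q^{-1}\Psi_0,\xi)|\le3$. Since $|P\Psi_0|\le3$, we get $|PQ\xi|\le3\|Q\|+3\|P\|$.
\end{proof}

\subsection{Large deviations}
The next statement follows from \cite{Bo05}. For complex potentials see \cite[Corollary 3.1, Propositions 3.1 and 3.3]{WWYZ}, with the parameter $K$ there taken to be a small power of $n$.

\begin{theorem}\label{ldt}
There is $\sigma=\sigma(\tau,d)\in(0,1)$ such that for large $n$, uniformly in $\alpha\in\mathrm{DC}(\kappa,\tau)$, bounded $E$ and $|y|\le h'<h$,
\[
\sup_xw_n(x+\ii y,E)\le L(E,y)+n^{-\sigma},\qquad
\mes\{x:w_n(x+\ii y,E)<L(E,y)-n^{-\sigma}\}\le e^{-n^\sigma}.
\]
\end{theorem}

\subsection{Subharmonic functions}
We write $\mu[u]=\frac1{2\pi}\Delta u$, and $\langle u\rangle_{z,r}$ for the mean of $u$ on $\partial\D(z,r)$. Jensen's formula reads
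\begin{equation}\label{jensen}
\langle u\rangle_{z,r}-\langle u\rangle_{z,\rho}=\int\min\Big(\log\frac r\rho,\ \log^+\frac r{|\zeta-z|}\Big)\dd\mu[u](\zeta),\qquad0<\rho<r.
\end{equation}
The \emph{content} $\cont X$ of $X\subset\CC$ is the infimum of $\sum r_i$ over coverings of $X$ by discs of radii $r_i$.

\begin{lemma}[Cartan's estimate \cite{Le}]\label{cartan}
Let $u\le M$ be subharmonic on $\D(E_0,10R)$, with $u\ge M-\varepsilon$ at some point of $\D(E_0,2R)$. Then for $t\ge1$,
\[
\cont\{E\in\D(E_0,2R):u(E)<M-Ct\varepsilon\}\le Re^{-t}.
\]
\end{lemma}

\begin{lemma}\label{two}
Let $u\le0$ be plurisubharmonic on $\D(E_0,4r)\times\D(\bar E_0,4r)$. Suppose that $u(E,\bar E)\le-1$ for $E$ in a subset of $\D(E_0,r)$ of area at least $\theta r^2$. Then $u(E,\bar E_0)\le-c(\theta)<0$ for all $E\in\D(E_0,r)$.
\end{lemma}
\begin{proof}
Use the coordinates $(E_0+r(\xi+\ii\xi'),\bar E_0+r(\xi-\ii\xi'))$ with $|\xi|,|\xi'|<2$. Then $u\le-1$ on a subset of $[-1,1]^2$ of measure at least $\theta$. By the two-constants theorem, a nonpositive subharmonic function on $\D(0,2)$ that is at most $-1$ on a subset of $[-1,1]$ of length $\theta/4$ is at most $-c(\theta)$ on $\D(0,1)$. Apply this in $\xi$ and then in $\xi'$, using Fubini's theorem.
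\end{proof}

\subsection{Semi-algebraic sets}
In a fixed number of variables, eliminating quantifiers increases the degree at most polynomially. A set of degree $B$ has at most $B^C$ components. If it lies in $[0,1]^d$ and contains no ball of radius $\varepsilon$, its measure is at most $B^C\varepsilon$. See \cite[Chapter 9]{Bo}. We also need the following form of \cite[Lemma 9.9]{Bo}. If $\mathcal S\subset[0,1]^{2d}$ has degree $B$ and measure at most $\eta$, and $\log(BM')\ll\log(1/\eta)$, then
\begin{equation}\label{steep}
\mes\{\alpha:(\alpha,m\alpha\bmod\Z^d)\in\mathcal S\text{ for some }M\le|m|\le M'\}\le B^C\big(M^{-1}+M'^C\eta^{\frac1{2d}}\big).
\end{equation}

\section{Area of the spectrum}
In this section $d=1$ and $\alpha$ is any irrational number. The main step is the following.

\begin{proposition}\label{density}
If $\Sigma$ has positive upper area density at $E_0\in\PP$, then $E_0$ is an interior point of $\Sigma$.
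\end{proposition}

\begin{proof}[Proof of Theorem \ref{area} and Corollary \ref{real}]
By the maximum principle, $\PP$ has no bounded component. It contains all large $E$, so it is connected. Suppose $\Sigma\cap\PP$ has positive area. By Proposition \ref{density}, $O=\PP\cap\operatorname{int}\Sigma$ is nonempty. As $O\ne\PP$, it has a boundary point in $\PP$. Take a point of $O$ close to that point, and the largest disc in $O$ centered there. This disc touches $\partial O$ at some $E_0\in\PP$. The density of $\Sigma$ at $E_0$ is at least $1/2$, which contradicts the proposition.

By (G1), $\supp\mathcal N\subset\Sigma$. Suppose $L$ is harmonic near $E_0\in\Sigma\cap\PP$, and let $k^\pm=\omega^\pm(E_0,0)$, so that $k^+>k^-$. For small $\eta>0$ and $E$ near $E_0$, the cocycle is uniformly hyperbolic at heights $\pm\eta$, with accelerations $k^\pm$. The harmonic functions $L(E,\pm\eta)\mp2\pi k^\pm\eta$ are at most $L(E)$ by convexity, with equality at $E_0$. Hence both equal $L(E)$. It follows that $[\omega](E,0)>0$ near $E_0$, so $\Sigma\cap\PP$ contains a disc, which is impossible.

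Finally, if $L\ge0$ is harmonic near one of its zeros, it vanishes on a disc. This cannot happen when $\{L=0\}\subset\R$, and the corollary follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{density}]
Let $L_0=L(E_0)$ and $k=[\omega](E_0,0)$. Let $\theta>0$ be smaller than the upper density, and let $\varepsilon$ be small in terms of $L_0,k,\theta$. Choose $\eta\le\varepsilon$ and then $r>0$ with these properties:
\begin{itemize}
\item $E_0\notin\Sigma_y$ for $0<|y|\le\eta$;
\item for $|E-E_0|\le4r$ we have $E\notin\Sigma_{\pm\eta}$, and $|L(E,y)-L_0|<\varepsilon$ for $|y|\le2\eta$;
\item $\Sigma\cap\D(E_0,r)$ has area at least $\theta r^2$.
\end{itemize}
Let $q$ be a large continued fraction denominator of $\alpha$, and put $f(z,E)=\tr M_q(z)$. By (G2), $|f|\le e^{q(L_0+\varepsilon)}$ for $|\im z|\le2\eta$ and $|E-E_0|\le4r$.

On a compact set of uniformly hyperbolic parameters, the unstable directions at $z$ and $z+q\alpha$ are close. Hence $|f|\ge c\|M_q\|$ there, and
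\begin{equation}\label{trace}
q^{-1}\log|f|\to L\quad\text{uniformly on that set.}
\end{equation}
In particular $|f|\ge e^{q(L_0-\varepsilon)}$ on $\im z=\pm\eta$. The number $N$ of zeros $z_j(E)$ of $f(\cdot,E)$ in the annulus $|\im z|<\eta$ is therefore independent of $E$. By Jensen's formula and \eqref{trace} near heights $\pm\eta$, we have $N/q\to k$.

The product below is symmetric in the zeros, so it is holomorphic in $(E,E')$. Thus
\[
u(E,E')=\frac1{q^2}\log\Big|\prod_{j=1}^Ne^{-q(L_0+\varepsilon)}f\big(\overline{z_j(\bar E')},E\big)\Big|
\]
is plurisubharmonic and nonpositive on $\D(E_0,4r)\times\D(\bar E_0,4r)$. We claim that
\begin{equation}\label{diag}
u(E,\bar E)\le-L_0/30\qquad\text{for }E\in\Sigma\cap\D(E_0,r).
\end{equation}

Put $b_j=|\im z_j(E)|$; we may assume that all $b_j>0$. By (G1) there is a real $q$-center $x$. Lemma \ref{small} gives $\log|f(x_i,E)|\le\frac34q(L_0+\varepsilon)+C$ at the points $x_i=x-i\alpha$, $q/4\le i\le3q/4$. Let $\mathfrak g\ge0$ be the Green's function of the annulus. The function $\log|f|+\sum_j\mathfrak g(\cdot,z_j)$ is harmonic, hence at least $q(L_0-\varepsilon)$. Therefore
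\[
\sum_j\sum_i\mathfrak g(x_i,z_j)\ge q^2L_0/11.
\]
Lifting to the strip and comparing with a half-plane gives
\[
\mathfrak g(x_i,z_j)\le\sum_{l\in\Z}k_j(x_i+l-\operatorname{Re}z_j),\qquad k_j(t)=\frac12\log\frac{t^2+4\eta^2}{t^2+b_j^2}.
\]
The function $k_j$ decreases in $|t|$ and has integral at most $2\pi\eta$. The points $x_i+l$ are $\frac1{2q}$-separated. Hence $\sum_i\mathfrak g(x_i,z_j)\le2\log(2\eta/b_j)+4\pi\eta q$. Since $N\le(k+1)q$ and $\eta$ is small,
\[
\sum_j\log(2\eta/b_j)\ge q^2L_0/25.
\]
Cauchy's estimate gives $|f(\bar z_j,E)|\le2b_j\eta^{-1}e^{q(L_0+\varepsilon)}$, and \eqref{diag} follows.

By Lemma \ref{two}, $u(E,\bar E_0)\le-c(\theta)L_0/30$ on $\D(E_0,r)$. Suppose this disc contains $E_1\notin\Sigma$. By \eqref{trace}, the zeros $z_j(E_0)$ approach the real axis uniformly as $q\to\infty$, while $|f(\cdot,E_1)|\ge e^{q(L_0-\varepsilon)}$ on a fixed neighborhood of that axis. Hence $u(E_1,\bar E_0)\ge-2\varepsilon(k+1)$. This is a contradiction for small $\varepsilon$.
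\end{proof}

\section{Resonances}
From now on $\alpha\in\mathrm{DC}(\kappa,\tau)$, $E$ is bounded and $|\im z|\le h'$. Constants are uniform in these parameters, and all scales are assumed large. We first show that transfer matrices are stable in the absence of centers.

\begin{lemma}\label{grad}
There is $C_1$ such that, if none of $z+j\alpha$, $0\le j\le n$, is an $s$-center for $E$, then
\[
|w_n(z',E')-w_n(z,E)|\le e^{-s}\qquad\text{for }|z'-z|+|E'-E|\le e^{-C_1s}.
\]
\end{lemma}
\begin{proof}
Let $B\ge2$ bound $\|S^{\pm1}\|$, and put $\lambda=\|M_n(z)\|$. Take solutions $\phi,\psi$ with $\Phi_0,\Psi_0$ orthonormal, $|\Phi_n|=\lambda$ and $|\Psi_n|=\lambda^{-1}$. Since there are no centers, $|\Phi_k|$ and $|\Psi_k|$ attain their maxima over $[0,n]$ within distance $s$ of an endpoint. So $|\Phi_k|\le B^s\lambda$ and $|\Psi_k|\le B^s$.

Let $\Gamma$ be the maximum of $|\phi_i\psi_j|$ over $0\le i\le j\le n+1$, attained at $(i,j)$. We claim that $\Gamma\le B^{2s}$. This is clear if $i<s$ or $i>n-s$. Otherwise consider $\xi_k=\Gamma^{-1}\phi_{\min(k,j)}\psi_{\max(k,j)}$. It is bounded by $1$ on $[0,n+1]$, has $|\xi_i|=1$, and solves the equation up to an error of size $\Gamma^{-1}$ at the site $j$. If $\Gamma\ge2B^s$, the exact solution with the same values at $i,i+1$ makes $z+i\alpha$ an $s$-center. This proves the claim.

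The Wronskian of $\phi,\psi$ has modulus one, so $|\Phi_k||\Psi_k|\le2(\Gamma+1)$. Consequently
\[
\|M_{n-k}(z+k\alpha)\|\,\|M_k(z)\|\le(\lambda^{-1}|\Phi_k|+\lambda|\Psi_k|)(|\Phi_k|+|\Psi_k|)\le e^{Cs}\lambda.
\]
By the product rule, $\|\nabla_{z,E}M_n\|\le ne^{Cs}\|M_n\|$. By stability, the same argument applies with $s+1$ in place of $s$ throughout an $e^{-Cs}$-neighborhood of $(z,E)$. So $w_n$ is $e^{Cs}$-Lipschitz there.
\end{proof}

Fix $\gamma>0$. If $L(E,y)\ge\gamma$, then Lemma \ref{small} with $k=l=s$ and Theorem \ref{ldt} give
\begin{equation}\label{rare}
\mes\{x:x+\ii y\text{ is an $s$-center for }E\}\le e^{-s^\sigma}.
\end{equation}
Integrate Lemma \ref{grad} in $x$ with $n=\lfloor e^{s^\sigma/2}\rfloor$, and use $|\int w_n\dd x-L|\le Cn^{-\sigma}$. This yields the familiar weak H\"older bound
\begin{equation}\label{holder}
|L(E',y)-L(E,y)|\le C\exp(-|\log r|^{\sigma/2})\qquad\text{if }L(E,y)\ge\gamma,\ |E'-E|\le r<1.
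\end{equation}

For $d=1$ we need a sharper consequence of Lemma \ref{grad}. If $n^{-C}\le r\le n^{-1}$, then
\begin{equation}\label{mean}
\langle w_n\rangle_{z,r}\ge L(E,\im z)-Cn^{-\sigma}.
\end{equation}
Indeed, the mean over the circle dominates the mean over the disc, to which Theorem \ref{ldt} applies line by line.

\begin{lemma}\label{sharp}
Let $d=1$, $\delta\ge n^{-\sigma/4}$ and $w_n(z,E)<L(E,\im z)-\delta$. Then some $z+j\alpha$, $0\le j\le2n$, is a $\lfloor c\delta^2n\rfloor$-center.
\end{lemma}
\begin{proof}
Since $|w_n(z+\alpha)-w_n(z)|\le C/n$, we have $w_n<L-\delta/2$ at the points $z+k\alpha$, $0\le k\le c\delta n$. The discs of radius $r=n^{-\tau-1}$ about them are disjoint. The mass of $\mu[w_n]$ on a compact substrip is bounded, because $0\le w_n\le C$. So one of these discs, centered at $z'$ say, has mass at most $C/(\delta n)$. Put $\rho=re^{-c'\delta^2n}$ with $c'$ small. By \eqref{jensen} and \eqref{mean}, $\langle w_n\rangle_{z',\rho}\ge L-\delta/4$. Thus $w_n$ varies by $\delta/4$ within distance $\rho$ of $z'$, and Lemma \ref{grad} provides the center.
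\end{proof}

Now let $K$ be a closed rectangle on which $L\ge\gamma$, and let $x$ be real.

\begin{definition}
A site $j\in\Z$ is \emph{$s$-regular} for $(x,E)$ if $w_{2s}(x+(j-s)\alpha,E)\ge\frac9{10}L(E)$. Otherwise it is \emph{$s$-singular}.
\end{definition}

Let $E\in K$. If $x+j\alpha$ is an $s$-center, then $j$ is $s$-singular by Lemma \ref{small}. Conversely,
\begin{equation}\label{singcenter}
j\text{ is $s$-singular}\ \Longrightarrow\ x+j'\alpha\text{ is an $\lfloor s^{\sigma/2}\rfloor$-center for some }|j'-j|\le s.
\end{equation}
Otherwise Lemma \ref{grad} would give a ball of deviations too large for Theorem \ref{ldt}.

Write $H_I$ for the restriction of $H(x)$ to an interval $I$, and $G_I=(H_I-\zeta)^{-1}$. If $j$ is $s$-regular for $E$, then $|\det(H_I-E)|\ge\frac12e^{1.8sL(E)}$ for some interval $I=I_s(j)$ with left endpoint $j-s+1$ or $j-s+2$ and right endpoint $j+s-1$ or $j+s$. Cramer's rule, the upper bound in Theorem \ref{ldt} and a Neumann series then give
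\begin{equation}\label{cramer}
|G_I(i,k)|\le e^{L(E)(s/4-|i-k|)}\qquad\text{for }|\zeta-E|\le e^{-Cs}.
\end{equation}

The next lemma takes the place of the self-adjoint bound on the resolvent by the distance to the spectrum.

\begin{lemma}\label{energy}
For $x$ outside a set $\Theta_s$ of measure at most $e^{-s^{\sigma/2}}$, the set of $E\in K$ for which the site $0$ is $s$-singular has content at most $e^{-s^{\sigma/2}}$.
\end{lemma}
\begin{proof}
Let $R=e^{-s^{\sigma/4}}$, and take an $R$-net $\{E_i\}$ of $K$ with at most $CR^{-2}$ points. Exclude those $x$ for which $w_{2s}(x-s\alpha,E_i)<L(E_i)-s^{-\sigma}$ for some $i$. By \eqref{holder} and Theorem \ref{ldt}, $w_{2s}\le L(E_i)+2s^{-\sigma}$ on $\D(E_i,10R)$. Apply Lemma \ref{cartan} with $t=cs^\sigma$ and sum over $i$.
\end{proof}

\section{Completeness}
Let $K\subset\PP$ be a closed rectangle and $A\ge2$ an integer. We say that $x$ has \emph{no double resonances} if the following holds.

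\begin{enumerate}[label=(ND)]
\item For all large $N$, no $E\in K$ has two $\lfloor N^{\sigma/24}\rfloor$-singular sites $j,m$ with $|j|\le N$ and $N^A/4\le|m|\le N^{A^2}$.
\end{enumerate}

\begin{theorem}\label{crit}
Suppose {\rm(ND)} holds for almost every $x$. Then for almost every $x$:
\begin{enumerate}[label={\rm(\arabic*)}]
\item {\rm(L1)} holds in $K$;
\item if $\Sigma\subset\operatorname{int}K$, the root vectors are complete;
\item if $d=1$, then $H(x)$ is localized in $\operatorname{int}K$.
\end{enumerate}
\end{theorem}

\subsection{Green's function on the spectrum}
Let $\Lambda$ be a finite interval or $\Z$. A sufficiently long finite interval $I$ with $i\in I\subset\Lambda$ is a \emph{shield} for $i$ at $\zeta$ if $\|G_I\|\le e^{C|I|}$ and $|G_I(i,p)|\le e^{-\gamma|I|/5}$ for each endpoint $p$ of $I$ that is not an endpoint of $\Lambda$. Let $p'$ be the neighbor of such a $p$ outside $I$. If $(H_\Lambda-\zeta)\xi=\delta_j$, the resolvent identity reads
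\begin{equation}\label{res}
\xi_i=\mathbf 1_{j\in I}\,G_I(i,j)-\sum_pG_I(i,p)\,\xi_{p'}.
\end{equation}

Suppose every site of $\Lambda$ has a shield. The homogeneous version of \eqref{res} shows that $H_\Lambda-\zeta$ has no bounded null vector. For finite $\Lambda$, apply \eqref{res} at a site maximizing $e^{\gamma|i-j|/10}|\xi_i|$. This gives
\begin{equation}\label{paste}
|G_\Lambda(i,j)|\le e^{Ct_j-\gamma|i-j|/10},
\end{equation}
where $t_j$ is the largest length of the chosen shields that contain $j$.

By \eqref{cramer}, $I_s(i)$ is a shield for an $s$-regular site $i$. Edges are handled as follows. If $\pm M$ are $s$-regular, let $\Lambda(M,s)$ be the smallest interval containing $I_s(-M)$ and $I_s(M)$. These two intervals are shields in $\Lambda(M,s)$ for all its sites with $|i|\ge M-1$. Moreover $I_t(i)\subset\Lambda(M,s)$ whenever $|i|\le M-2$ and $t\le s$.

Put $A'=2A^2+1$ and
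\[
\mathcal G_s=\{E\in K:\text{for all }t\ge s,\text{ every site }|j|\le t^{A'}\text{ is $t$-regular}\}.
\]
Fix a large $s_0$. Let $s(x)$ be the least $s\ge s_0$ such that $x+j\alpha\notin\Theta_t$ for all $t\ge s$ and $|j|\le t^{A'}$. By Lemma \ref{energy},
\begin{equation}\label{good}
\int s(x)\dd x<\infty,\qquad\cont(K\setminus\mathcal G_s)\le e^{-s^{\sigma/3}}\quad\text{for }s\ge s(x).
\end{equation}
So most horizontal and vertical segments across $K$ lie in $\mathcal G_s$.

For $\zeta\in\mathcal G_s$, shield the site $i$ at scale $t(i)=\max(s,\lceil|i|^{1/A'}\rceil)$. Apply \eqref{paste} on $\Lambda(M,t(M))$ and let $M\to\infty$. We obtain a symmetric matrix $G(\zeta)$ that satisfies \eqref{paste} and whose $j$-th column is the unique bounded solution of $(H-\zeta)\xi=\delta_j$. By uniqueness and \eqref{paste}, each column is a continuous $\ell^2$-valued function on $\mathcal G_s$. Off $\Sigma$, the matrix $G(\zeta)$ is the resolvent.

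For a closed rectangle $Q\subset K$ with $\partial Q\subset\mathcal G_s$, define the matrix
\[
\Pi(Q)=-\frac1{2\pi\ii}\oint_{\partial Q}G(\zeta)\dd\zeta.
\]
It is additive in $Q$, but need not be a bounded operator.

\begin{lemma}\label{far}
Suppose each site within distance $\rho$ of $i$ has a shield that is valid for all $\zeta\in Q$. Then
\[
|\Pi(Q)(i,j)|\le Ce^{-\gamma\rho/10}\sup_{\zeta\in\partial Q,\ k}|G(\zeta)(k,j)|.
\]
The same holds with $G_\Lambda$ in place of $G$.
\end{lemma}
\begin{proof}
Iterate \eqref{res}, stopping each path once the total length of its shields exceeds $\rho$. The terms without a factor $G$ are holomorphic on $Q$ and integrate to zero. The coefficients of the remaining terms have total modulus at most $e^{-\gamma\rho/10}$.
\end{proof}

\subsection{Construction of root vectors}
Let $\mathcal R(V)$ be the closed span of the root vectors with eigenvalue in $V$.

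\begin{proposition}\label{roots}
Let $x$ satisfy {\rm(ND)} and $s(x)<\infty$. Let $V\subset K$ be a closed rectangle with $\partial V\subset\mathcal G_s$ for some $s$. Then $\Pi(V)\delta_m\in\mathcal R(V)$ for every $m\in\Z$.
\end{proposition}
\begin{proof}
\emph{Step 1: subdivision.} Take a large perfect square $N_0$. For $k\ge1$ put
\[
N_k=N_{k-1}^A,\qquad s_k=N_{k-1}^{1/2},\qquad\ell_k=\lfloor N_{k-1}^{\sigma/24}\rfloor,\qquad r_k=\exp(-N_{k-1}^{\sigma/12}).
\]
By \eqref{good}, there are nested subdivisions of $V$ in which level $k$ consists of at most $Cr_k^{-2}$ rectangles, of diameter at most $r_k$ and with boundaries in $\mathcal G_{s_k}$. On these boundaries,
\begin{equation}\label{gbound}
|G(i,j)|\le e^{Cs_k-\gamma|i-j|/10}\qquad\text{for }|j|\le N_{k+1}.
\end{equation}
Since $r_k\le e^{-C\ell_k}$, a site that is $\ell_k$-regular at one point of a rectangle of level $k$ has a shield valid on the whole rectangle.

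Call a rectangle $Q$ of level $k$ \emph{active} if some $E_Q\in Q$ has an $\ell_k$-singular site in $[-N_{k-1},N_{k-1}]$. In that case (ND) shows that
\begin{equation}\label{annulus}
\text{all sites }N_k/4\le|i|\le N_{k+1}\text{ are $\ell_k$-regular for }E_Q.
\end{equation}
Let $\mathcal F_1$ be the family of active rectangles of level $1$. Let $\mathcal F_{k+1}$ consist of the active rectangles of level $k+1$ that lie in members of $\mathcal F_k$. With $\chi_k$ the indicator of $[-N_k/2,N_k/2]$, put
\[
T_k=\sum_{Q\in\mathcal F_k}\chi_k\Pi(Q)\chi_k.
\]
Below, $|X|_1$ denotes the sum of the moduli of the entries of $X$. It dominates both the norm and the trace.

\emph{Step 2: convergence.} Let $Q'$ be a rectangle of level $k+1$ inside some $Q\in\mathcal F_k$. If $Q'$ is not active, Lemma \ref{far} with $\rho=N_k/2$ bounds the entries of $\chi_k\Pi(Q')\chi_k$ by $e^{Cs_{k+1}-cN_k}$. If $Q'$ is active, the same bound holds for the entries of $\chi_{k+1}\Pi(Q')\chi_{k+1}-\chi_k\Pi(Q')\chi_k$. Here we use \eqref{annulus} for $Q$, Lemma \ref{far} with $\rho=N_k/4$, and symmetry. The numbers of rectangles and of entries are $e^{o(N_k)}$. By additivity,
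\[
|T_{k+1}-T_k|_1\le e^{-cN_k}.
\]
Hence $T_k$ converges in norm to an operator $T$, and $\tr T_k$ is bounded.

In the same way, the inactive rectangles of level $1$ contribute at most $e^{-cN_0}$ to $\chi_1\Pi(V)\delta_m$ once $N_0\ge2|m|$. Together with \eqref{gbound} this gives
\begin{equation}\label{approx}
\|T\delta_m-\Pi(V)\delta_m\|\le Ce^{-cN_0}.
\end{equation}

\emph{Step 3: a polynomial identity.} For $Q\in\mathcal F_k$ let $\Lambda=\Lambda(N_k,\ell_k)$, formed at $E_Q$. On $\partial Q$, shield the sites $|i|<N_k/4$ at scale $s_k$ and the others at scale $\ell_k$. Then $G_\Lambda$ satisfies \eqref{gbound} on $\partial Q$. Let $P_Q$ be the Riesz projection of $H_\Lambda$ for $Q$, extended by zero.

By the resolvent identity, the entries of $\chi_k(G-G_\Lambda)\chi_k$ are at most $e^{-cN_k}$ on $\partial Q$. By Lemma \ref{far} in $\Lambda$, so are those of $P_Q-\chi_kP_Q\chi_k$. Therefore
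\[
\Big|T_k-\sum_{Q\in\mathcal F_k}P_Q\Big|_1\le e^{-cN_k}.
\]
Taking traces, we see that $\sum_Q\operatorname{rank}P_Q$ is bounded in $k$.

Let $p_k$ be the monic polynomial whose roots are the eigenvalues of the operators $H_\Lambda|_{\operatorname{Ran}P_Q}$, $Q\in\mathcal F_k$, with multiplicity. Its degree is bounded, its roots lie in $V$, and $p_k(H_\Lambda)P_Q=0$. The operator $p_k(H)-p_k(H_\Lambda)$ has bounded norm and vanishes on $\operatorname{Ran}\chi_k$ for large $k$. So $\|p_k(H)P_Q\|\le Ce^{-cN_k}$, and $p_k(H)T_k\to0$.

Along a subsequence, $p_k$ converges to a monic polynomial $p$ with roots in $V$, and $p(H)T=0$. Hence $T\delta_m\in\ker p(H)\subset\mathcal R(V)$. Now let $N_0\to\infty$ in \eqref{approx}.
\end{proof}

\subsection{Proof of Theorem \ref{crit}}
(1) Let $\psi$ be a polynomially bounded solution at $E\in K$, with $\psi_j\ne0$. By \eqref{cramer} and the homogeneous form of \eqref{res}, the site $j$ is $\ell$-singular for all large $\ell$. Given a large $n$, put $N=\lceil n^{1/A^2}\rceil$. By (ND), there is no $\lfloor N^{\sigma/24}\rfloor$-center $x+m\alpha$ with $N^A\le m\le n$. Lemma \ref{grad} and Theorem \ref{ldt} give $w_{n-N^A}(x+N^A\alpha,E)\to L(E)$. Since $N^A=o(n)$, also $w_n(x,E)\to L(E)$.

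By Ruelle's deterministic Oseledets theorem \cite{Ru}, one solution decays at $+\infty$ at rate exactly $L(E)$, and any independent solution $\phi$ grows at that rate. So $\psi$ is the decaying one. If $f$ decays at least at this rate, then so does
\[
\psi_n\sum_{0\le k\le n}\phi_kf_k+\phi_n\sum_{k>n}\psi_kf_k.
\]
Up to a constant factor, this sequence solves $(H-E)\xi=f$ for $n>0$. Every $\ell^2$ solution differs from that solution by a multiple of $\psi$. Induction gives the claim for root vectors. The argument at $-\infty$ is the same.

(2) Choose $V$ with $\Sigma\subset\operatorname{int}V$. Then $\Pi(V)$ is the identity, and Proposition \ref{roots} applies.

(3) By \eqref{good}, each point of $\operatorname{int}K$ is interior to a rectangle $V\subset\operatorname{int}K$ as in Proposition \ref{roots}. Let $\phi\perp\mathcal R(V)$ and $E\in\operatorname{int}V\setminus\Sigma$. The operator $R=(H-E)^{-1}$ preserves $\mathcal R(V)$, so $\langle R\,\Pi(V)\delta_m,\phi\rangle=0$. Since $(\zeta-E)RG(\zeta)\delta_m=G(\zeta)\delta_m-R\delta_m$, this means
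\begin{equation}\label{cauchy}
\langle(H-E)^{-1}\delta_m,\phi\rangle=\frac1{2\pi\ii}\oint_{\partial V}\frac{\langle G(\zeta)\delta_m,\phi\rangle}{\zeta-E}\dd\zeta.
\end{equation}
The right side is holomorphic in $\operatorname{int}V$. These local extensions agree, because $\Sigma\cap\PP$ is nowhere dense by Theorem \ref{area}. This proves (L3).

For (L2), let $D$ be a rational disc that meets $\Sigma$ and whose concentric triple $3D$ lies in $K$. The set of $x$ for which $H(x)$ has no eigenvalue in $3D$ is measurable and shift invariant. Suppose it is not null, so that it has full measure. Take a square $V$ between $\frac32D$ and $3D$ with $\partial V\subset\mathcal G_{s(x)+C}$. Then $\mathcal R(V)=\{0\}$. By \eqref{cauchy}, the resolvent entries $G(n,m)$, $m\in\{0,1\}$, extend holomorphically to $D$, with the bound $Ce^{Cs(x)}$. By \eqref{good}, the functions
\[
h_n(E)=\frac1n\int\log\big\|(G(E)(n+i,m))_{i,m\in\{0,1\}}\big\|\dd x
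\]
are subharmonic on $D$ and uniformly bounded above.

For $E\notin\Sigma$ and $n\ge1$, the block in this formula has norm comparable to $\|M_n(x)\|^{-1}$, by uniform hyperbolicity. Hence $h_n\to-L$ almost everywhere on $D$, by Theorem \ref{area}. So $-L$ is subharmonic, and $L$ is harmonic on $D$. This contradicts the second assertion of Theorem \ref{area}.\qed

\section{Elimination of double resonances}
Let $n=n(N)=\lfloor\lfloor N^{\sigma/24}\rfloor^{\sigma/2}\rfloor$. Let $\mathcal B_N$ be the set of $(\alpha,x)$ such that $x$ and $x+m\alpha$ are $n$-centers for the same $E\in K$, for some $m$ with $N^A/8\le|m|\le2N^{A^2}$. By \eqref{singcenter}, shift invariance and the Borel--Cantelli lemma, (ND) holds almost surely if
\begin{equation}\label{sum}
\sum_NN\mes\mathcal B_N<\infty.
\end{equation}
Here the measure may be taken in $(\alpha,x)$, or in $x$ with $\alpha$ fixed.

Replace $v(x+j\alpha)$, $|j|\le n$, by polynomials in $(\alpha,x)$ of degree $n^C$, with error at most $e^{-Cn}$. By stability, we obtain a semi-algebraic set $\mathcal A_n\subset[0,1]^{2d}\times K$ of degree at most $n^C$ such that
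\[
x\text{ is an $n$-center}\ \Longrightarrow\ (\alpha,x,E)\in\mathcal A_n\ \Longrightarrow\ x\text{ is an $(n-2)$-center}.
\]

\begin{lemma}\label{wegner}
Let $0<a<1$, and let $X\subset K$ be semi-algebraic of degree at most $n^C$ with $\cont X\le e^{-n^a}$. Then the set of $x$ that are $(n-2)$-centers for some $E\in X$ has measure at most $e^{-n^c}$.
\end{lemma}
\begin{proof}
$X$ has at most $n^C$ components, each of diameter at most $2e^{-n^a}$. Fix a point in each. By stability, every such $x$ is an $\lfloor n^{a/2}\rfloor$-center for one of these points. Now use \eqref{rare}.
\end{proof}

\subsection{Proof of Theorem \ref{ae}}
Fix $\kappa,\gamma>0$ and a rectangle $K$. Let $\Gamma$ be the set of $\alpha\in\mathrm{DC}(\kappa,d+1)$ for which $L\ge\gamma$ on $K$. For each $x$ consider
\[
\{(\alpha,\theta):(\alpha,x,E)\in\mathcal A_n\text{ and }(\alpha,x+\theta\bmod\Z^d,E)\in\mathcal A_n\text{ for some }E\in K\}.
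\]
If $\alpha\in\Gamma$ and $x\notin\Theta_{n-2}(\alpha)$, then Lemmas \ref{energy} and \ref{wegner} show that the fiber over $\alpha$ contains no ball of radius $e^{-n^c}$. Let $\mathcal S_x$ be the union of all fibers containing no such ball. It is semi-algebraic of degree at most $n^C$ and has measure at most $n^Ce^{-n^c}$. Apply \eqref{steep} to $\mathcal S_x$ and integrate in $x$. This gives
\[
\mes\big(\mathcal B_N\cap(\Gamma\times\T^d)\big)\le n^CN^{-A}+e^{-n^c}
\]
for large $N$, with $C$ independent of $A$. So \eqref{sum} holds on $\Gamma\times\T^d$ for large $A$. Now apply Theorem \ref{crit} for countably many $\kappa,\gamma,K$. For $d=1$, the local extensions in (L3) agree by Theorem \ref{area}.\qed

\subsection{Fixed frequency}
Let $d=1$ and fix a Diophantine $\alpha$. A \emph{window} $(\Omega,J)$ consists of a bounded domain $\Omega\subset\CC$ and a compact interval $J\subset(-h,h)$ such that $L>0$ on $\bar\Omega\times J$ and the cocycle is uniformly hyperbolic on $\bar\Omega\times\partial J$. By (G3), every $(E,y)$ with $L(E,y)>0$ lies in a small window. A window is \emph{simple} if some $E_*\in\Omega$ has $[\omega](E_*,y)\le1$ for all $y\in J$.

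For a given window, let $Z_n(m)$ be the set of $E\in\Omega$ for which $z$ and $z+m'\alpha$ are both $n$-centers, for some $z$ with $\im z\in J$ and some integer $m'$ with $|m'-m|\le n/8$.

\begin{proposition}\label{prop}
Let $(\Omega_1,J_1)$ be a window and $(\Omega_2,J_2)$ a simple window, with $J_1\subset J_2$ and $\Omega_1\cap\Omega_2\ne\emptyset$. Let $K\subset\Omega_1$ be compact and $C_2>2$. Then for large $n$ and $n^2\le|m|\le n^{C_2}$, the sets of the first window satisfy $\cont(Z_n(m)\cap K)\le e^{-n^c}$.
\end{proposition}

We prepare the proof by attaching a subharmonic function to a window. Choose a slightly larger interval $J'$ such that $L\ge\gamma>0$ on $\bar\Omega\times J'$ and the cocycle is uniformly hyperbolic on $\bar\Omega\times(J'\setminus\operatorname{int}J)$. Let $\beta(y)=C\operatorname{dist}(y,J)$, with $C$ so large that $\beta$ exceeds $L$ and all $w_n$ near $\partial J'$. On $(\CC/\Z)\times\Omega$ define
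\[
W_n=\max(w_n,\beta),\qquad W=\max(L,\beta)\qquad\text{for }\im z\in J',
\]
and $W_n=W=\beta$ elsewhere. Put $g_n=W-W_n$ and
\[
\mathcal D_n(E,t)=\int g_n(z+t,E)\dd\mu[W_n(\cdot,E)](z),\qquad t\in\R.
\]

The measures $\mu[W_n]$ and $\mu[W]$, taken in $z$, have the same finite mass, and $\mu[W]$ is invariant under real translations. The function $g_n$ has compact support in $z$. By Theorem \ref{ldt}, $g_n\ge-n^{-\sigma}$, and $\int|g_n|\dd x\le Cn^{-\sigma}$ on each horizontal line. Green's formula then gives
\begin{equation}\label{defect}
-Cn^{-\sigma}\le\mathcal D_n(E,t)=F(E)-u_n(E)+O(n^{-\sigma}),
\end{equation}
where
\[
F=\int W\dd\mu[W],\qquad u_n=\int W_n(\cdot+t)\dd\mu[W_n].
\]

Since $F(E)-F(E')=\int(W_E-W_{E'})\dd(\mu[W_E]+\mu[W_{E'}])$, the function $F$ has the modulus of continuity \eqref{holder}. The function $u_n$ is subharmonic. Indeed, $dd^cW_n$ is a closed positive current with compact support in $z$, so for a test function $\chi(E)\ge0$,
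\[
\int W_n(\cdot+t)\,dd^c\chi\wedge dd^cW_n=\int\chi\,dd^cW_n(\cdot+t)\wedge dd^cW_n\ge0.
\]

The next lemma shows that a small positive value of $\mathcal D_n$ forces a value of definite size at a smaller scale.

\begin{lemma}\label{gap}
\begin{enumerate}[label={\rm(\arabic*)}]
\item If $E\in Z_n(m)$, then $\mathcal D_n(E,m\alpha)\ge\gamma/20$.
\item Let $n^{-\sigma/5}\le\varepsilon\le1$ and $n'=\lfloor c\varepsilon^2n\rfloor$. Then $\{E:\mathcal D_n(E,m\alpha)>\varepsilon\}$ is covered by at most $C\varepsilon^{-2}$ sets $Z_{n'}(m')$ with $|m'-m|\le3n$.
\item If $[\omega](E_*,\cdot)\le1$ on $J$, then $E_*\notin Z_n(m)$ for $3n\le|m|\le n^C$ and large $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $z$ be as in the definition of $Z_n(m)$. Put $t=m\alpha$ and $z_i=z-i\alpha$ for $3n/8\le i\le5n/8$. By Lemma \ref{small}, $w_n\le\frac34L+o(1)$ at $z_i$ and at $z_i+t$. The discs $\D(z_i,r)$, $r=n^{-\tau-1}$, are disjoint. On these discs and their translates by $t$, Cauchy's estimate gives $\|\partial_zM_n\|\le e^{nL+o(n)}$. Hence both $g_n$ and $g_n(\cdot+t)$ are at least $\varphi-o(1)$ everywhere, where
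\[
\varphi(\zeta)=\sum_i\min\Big(\frac\gamma4,\ \frac1n\log^+\frac r{|\zeta-z_i|}\Big).
\]
Put $\rho=re^{-\gamma n/4}$. By \eqref{jensen} and \eqref{mean},
\[
\mathcal D_n+o(1)\ge\int\varphi\dd\mu[W_n]=\frac1n\sum_i\big(\langle W_n\rangle_{z_i,r}-\langle W_n\rangle_{z_i,\rho}\big)\ge\frac\gamma{16}-o(1).
\]

(2) Write $g=g_n$ and $g^t=g_n(\cdot+m\alpha)$, and let $\delta=c'\varepsilon$. Suppose that $\{g>\delta\}$ and $\{g^t>\delta\}$ are disjoint. The subharmonic function $\widetilde W=\max(W_n,W-2\delta)$ equals $W_n$ on the open set $\{g<2\delta\}$, which contains $\{g^t>\delta\}$. Also $|\widetilde W-W|\le2\delta$. Therefore
\[
\mathcal D_n\le C\delta+\int g^t\dd\mu[\widetilde W]=C\delta+\int g^t\dd\mu[W]+\int(\widetilde W-W)\dd\mu[g^t]\le C\delta.
\]
For small $c'$ this is at most $\varepsilon$.

So if $\mathcal D_n>\varepsilon$, there is $z$ with $\im z\in J'$ such that $w_n<L-\delta$ at both $z$ and $z+m\alpha$. By Lemma \ref{sharp}, $z+i\alpha$ and $z+(m+j)\alpha$ are $n'$-centers for some $0\le i,j\le2n$. Uniform hyperbolicity forces $\im z\in J$. It remains to cover the possible values of $m+j-i$ by intervals of length $n'/8$.

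(3) Suppose this fails along a sequence $n\to\infty$, with centers $z$ and $z+m'\alpha$. We may assume that $\im z\to y_*\in J$. Consider the points $z-i\alpha$ and $z+(m'-i)\alpha$ for $n/8\le i\le7n/8$. There are $3n/2+O(1)$ of them, and the discs of radius $r=n^{-C'}$ about them are disjoint. At each point $w_n\le\frac78L+o(1)$.

As in (1), the means of $W_n$ on the circles of radii $r$ and $re^{-\gamma n/8}$ differ by at least $\gamma/8-o(1)$. By \eqref{jensen}, each disc has $\mu[W_n]$-mass at least $(1-o(1))/n$. Since $\mu[W_n]\to\mu[W]$ weakly, the line $\im z=y_*$ has $\mu[W]$-mass at least $3/2$. But this mass equals $[\omega](E_*,y_*)\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Let $c_1$ and then $\varepsilon_*$ be small constants, suitable for both windows. Put $R(\varepsilon)=\exp(-\varepsilon^{-1/2})$. For $n^{-\sigma/5}\le\varepsilon\le\varepsilon_*$ and $\D(E_0,10R(\varepsilon))\subset\Omega$, call $(n,m,\varepsilon,E_0)$ \emph{bad} if
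\[
\cont\big(Z_n(m)\cap\D(E_0,2R(\varepsilon))\big)>e^{-c_1/\varepsilon}.
\]

In that case $\mathcal D_n(\cdot,m\alpha)>\varepsilon$ on all of $\D(E_0,2R(\varepsilon))$. Indeed, by \eqref{defect} and \eqref{holder}, $u_n\le F(E_0)+\varepsilon$ on $\D(E_0,10R(\varepsilon))$. At a point with $\mathcal D_n\le\varepsilon$ we would have $u_n\ge F(E_0)-2\varepsilon$. On the part of $Z_n(m)$ in this disc, $u_n\le F(E_0)-\gamma/30$ by Lemma \ref{gap}(1). Lemma \ref{cartan} would then contradict badness.

By Lemma \ref{gap}(2), the disc $\D(E_0,2R(\varepsilon))$ is therefore covered by $C\varepsilon^{-2}$ sets $Z_{n'}(m')$. Let $|E_0'-E_0|\le R(\varepsilon)$ and $\varepsilon'=\min(\varepsilon^{2/3},\varepsilon_*)$. One of these sets meets $\D(E_0',R(\varepsilon))$ in content at least $c\varepsilon^2R(\varepsilon)$, which exceeds $e^{-c_1/\varepsilon'}$. Thus, as long as the parameters stay in the allowed range,
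\begin{equation}\label{step}
(n,m,\varepsilon,E_0)\text{ is bad}\ \Longrightarrow\ (n',m',\varepsilon',E_0')\text{ is bad for some }|m'-m|\le3n.
\end{equation}
Here $\varepsilon^3n\le n'\le n/2$.

Suppose that $(n,m,\varepsilon_0,E_0)$ is bad for the first window, with $\varepsilon_0=n^{-\sigma/50}$ and $E_0\in K$. Apply \eqref{step} with $E_0$ fixed until $\varepsilon$ reaches $\varepsilon_*$. Since $\sum_i(2/3)^i=3$, the scale is then still at least $\varepsilon_0^9n$. Next move $E_0$ along a path in $\Omega_1$ to a fixed point of $\Omega_1\cap\Omega_2$. Pass to the second window, which preserves badness because $J_1\subset J_2$. Then move along a path in $\Omega_2$ to $E_*$.

For small $\varepsilon_*$ these paths stay far enough from the boundaries, and they require a bounded number of steps. So all scales exceed $n^{1/2}$, every step is allowed, and $m$ changes by at most $6n$ in total. We end with $E_*\in Z_{n'}(m')$, where $3n'\le|m'|\le n'^{\,3C_2}$. This contradicts Lemma \ref{gap}(3).

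Hence no such quadruple is bad. Covering $K$ by $CR(\varepsilon_0)^{-2}$ discs completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{fixed}}
Suppose we have windows as in Proposition \ref{prop}, with $0\in J_1$, and a rectangle $K\subset\Omega_1$. Take $A=2$. For each $m$ in the definition of $\mathcal B_N$, the set
\[
\{E\in K:(\alpha,x,E)\in\mathcal A_n\text{ and }(\alpha,x+m\alpha\bmod1,E)\in\mathcal A_n\text{ for some }x\}
\]
is semi-algebraic of degree at most $n^C$ and lies in $Z_{n-2}(m)$. Proposition \ref{prop} and Lemma \ref{wegner} give \eqref{sum}, and Theorem \ref{crit} applies. So it suffices to find such windows around each energy in question.

(1) A small window around $(E,0)$ is itself simple, and we use it twice.

In the other two cases we may assume that $v_0$ has minimal period $1$, after multiplying the frequency and the phase by an integer. We use the following elementary fact. If $|v-E|>2$ on a line $\im z=y$, then $E\notin\Sigma_y$ by a Neumann series. The continued fraction $\mathfrak m(z)=E-v(z)-1/\mathfrak m(z-\alpha)$ is holomorphic near this line. It satisfies $|\mathfrak m-(E-v)|<1$ and $L=\int\log|\mathfrak m|\dd x$, and it has the same winding number as $E-v$. Hence:
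\begin{equation}\label{count}
\text{between two such lines, $\textstyle\sum_y[\omega](E,y)$ equals the number of roots of $v=E$.}
\end{equation}

(2) We measure heights relative to $v_0$, and let $p$ be its degree. For $E\notin\R$ we have $L(E,\cdot)>0$ at every height \cite[Lemma 5.3]{WWYZ}. So any bounded domain with closure in $\CC\setminus\R$, together with any sufficiently large interval $[-Y,Y]$, is a window. A small window around the given energy meets one of the two half-planes. It is therefore enough to find, in each half-plane, an $E_*$ with $[\omega](E_*,\cdot)\le1$ everywhere.

View $v_0$ as a Laurent polynomial in $\zeta=e^{2\pi\ii z}$. Let $E=\xi^p$ be large and $\varpi=e^{2\pi\ii/p}$. The equation $v_0=E$ has $p$ large roots $\zeta_i=b\varpi^i\xi(1+O(1/\xi))$, where $b\ne0$ and the last factor is holomorphic in $1/\xi$. For $i\ne j$ we claim that
\[
\zeta_i/\zeta_j=\varpi^{i-j}(1+b_{ij}\xi^{-k}+\cdots)\qquad\text{with }b_{ij}\ne0\text{ and }1\le k=k_{ij}\le p-1.
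\]
Otherwise $v_0(\varpi^{i-j}\zeta)-v_0(\zeta)$ is bounded as $\zeta\to\infty$. Its coefficients of positive order then vanish. Since $v_0$ is real, so do those of negative order, and this contradicts minimality of the period.

Hence, for $\arg E$ outside a finite set and $|E|$ large, the heights of these roots differ by at least $c|\xi|^{1-p}$. The same holds for the $p$ small roots, by reflection. Separate all $2p$ heights by horizontal lines at distance at least $c|\xi|^{1-p}$ from each of them. On such a line with $|\zeta|\ge1$, all but one of the factors $|\zeta-\zeta_i|$ are at least $c|\xi|$, and the remaining one is at least $c|\xi|^{2-p}$. So
\[
|v_0-E|\ge c\prod_i|\zeta-\zeta_i|\ge c|\xi|>2.
\]
Lines with $|\zeta|\le1$ are treated symmetrically. By \eqref{count}, we may take $E_*=E$.

(3) Let $e_0$ lie in the closed unit neighborhood of $v_0(\T)$. Choose $\eta>0$ and a disc $D$ about $e_0$ such that $|v_0-e|\ge c$ on $\im z=\pm\eta$ for all $e\in\bar D$. On a smaller disc in $D$, the roots $z_i(e)$ of $v_0=e$ in $|\im z|<\eta$ are simple and holomorphic in $e$. If $\im z_i\equiv\im z_j$, then $z_i-z_j$ is a real constant and hence a period of $v_0$, so $i=j$. Thus for some $e_*\in D$ the roots have distinct heights. Fix lines separating these heights.

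For large $|\lambda|$, the cocycle is uniformly hyperbolic on $\lambda\bar D\times\{\pm\eta\}$, with $L\ge\log(c|\lambda|-1)$ and with accelerations independent of $\lambda$. By convexity, $L>0$ on $\lambda\bar D\times[-\eta,\eta]$. So $(\lambda D,[-\eta,\eta])$ is a window, and it is simple by \eqref{count} at $E_*=\lambda e_*$. Finitely many discs $D$ suffice, and the sets $\lambda D$ cover $\Sigma$ when $|\lambda|\ge2$. The resulting threshold depends only on $v_0$. Energies outside $\Sigma$ are covered by (1).\qed

\end{document}
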